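\documentclass{amsproc}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\OO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\Pic}{\mathrm{Pic}}
\newcommand{\Pstr}{\mathrm{Pic}^{\mathrm{str}}}
\newcommand{\Psol}{\mathrm{Pic}^{\mathrm{sol}}}
\newcommand{\Pdag}{\mathrm{Pic}^{\dagger}}
\newcommand{\Ch}{\mathrm{Ch}}
\newcommand{\CW}{\mathbf{CW}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Het}{\mathrm{H}^1_{\mathrm{et}}}
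\newcommand{\HdR}{\mathrm{H}^1_{\mathrm{dR}}}
\newcommand{\tPhi}{\widetilde{\Phi}}
\newcommand{\Yb}{\overline{Y}}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\Spm}{Sp}

\begin{document}

\title[Rank one solvable connections on smooth varieties]{Rank One Solvable
$p$-adic Connections on Smooth Varieties and Abelian Characters via the
Albanese Variety}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the rank one overconvergent isocrystals on an arbitrary smooth
variety $X$ of characteristic $p$. Over an algebraically closed field of
coefficients, their group is the direct sum of three terms: the stratified line
bundles on $X$, an explicit group of characters of $\pi_1(X)$, and the universal
cover of the local-local part of the formal group of the Picard variety. Galois
descent then gives the answer over every complete field. We assume no Frobenius
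structure, no condition on the exponents, and no good compactification or
lifting of $X$. The case of the affine line gives Pulita's classification of
rank one solvable equations over the Robba ring. The third term has no
counterpart there. It vanishes exactly when the Albanese variety of $X$ is
ordinary.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

\subsection{}
Let $K$ be a complete ultrametric field containing $\QQ_p$. Let
$K_\infty:=K(\mu_{p^\infty})$, with residue field $k_\infty$. The Main Theorem of
Pulita \cite[\S3.1]{Pu} classifies the rank one solvable differential modules
over the Robba ring in a variable $T$:
\begin{equation}\label{pulita}
\Psol(\cR_{K_\infty})\;\cong\;\ZZ_p/\ZZ\;\oplus\;
\CW(tk_\infty[t])/(F-1)\CW(tk_\infty[t]).
\end{equation}
Here $t$ is the reduction of $T^{-1}$, and $\CW$ denotes Witt covectors. The
first term records the exponent, and the second an Artin--Schreier--Witt
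character. By an elementary reduction (cf.\ \ref{robba}), formula \eqref{pulita}
amounts to the classification of rank one overconvergent isocrystals on the
affine line.

In this paper the line is replaced by any smooth variety $X$. Four questions
arise.
\begin{enumerate}
\item What takes the place of the exponent?
\item Does every object of finite order come from a character of $\pi_1(X)$?
\item Do exponents and characters still account for all objects?
\item Which objects are defined over a given complete field?
\end{enumerate}

\subsection{Earlier work}
The exponentials that realize \eqref{pulita} go back to Dwork, Robba and Matsuda
\cite{Ma}. Chiarellotto and Pulita \cite{CP} used them to study characters over
imperfect residue fields, and Richard \cite{Ri} used them to compute radii and
indices. Kedlaya proved that a solvable module of any rank over the Robba ring
becomes regular on a finite cover \cite[Ch.~22]{Ke2}, and extended this to
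families \cite{Ke3}. These theorems describe the behaviour near a boundary.

On a variety, rank one objects \emph{with a Frobenius structure} are described by
characters, by the work of Crew \cite{Cr} and Tsuzuki \cite{Ts}. Without
Frobenius structure, the closest results known to us are the following. Esnault
and Shiho \cite{ES} proved that rank one convergent isocrystals on a simply
connected smooth projective variety are trivial. Katsigianni extended this to log
extendable objects on open varieties \cite{Ka1}, and studied the moduli of rank
one crystalline isocrystals on a projective curve \cite{Ka2}. Lazda and P\'al
\cite{LP} answered question (2), in all ranks, for smooth projective varieties.

\subsection{}
Let the field of coefficients $C$ be algebraically closed, with maximal ideal
$\m$. Let $A$ be the Albanese variety of $X$, of dimension $g$ and $p$-rank $r$.
We prove (cf.\ Theorem \ref{main}) that the group of rank one overconvergent
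isocrystals is
\begin{equation}\label{intro}
\Pdag(X/C)\;\cong\;\Pstr(X)\;\oplus\;\Ch(X)\;\oplus\;\Phi^\circ(\m^\flat).
\end{equation}
The term $\Pstr(X)$ is the group of stratified line bundles on $X$. For
$X=\mathbb{G}_m$ it is $\ZZ_p/\ZZ$. The term $\Ch(X)$ consists of the continuous
characters $\pi_1(X)\to1+\m$ having a power that comes from $A$. It is an
extension of $C^r$ by the Artin--Schreier--Witt group $\Het(X,\QQ_p/\ZZ_p)$.
Finally, $\Phi^\circ$ is the local-local part of the formal group of $A^\vee$,
and $\Phi^\circ(\m^\flat)$ is an open polydisc of dimension $g-r$ over the tilt
of $C$.

So the answer to question (2) is yes, and the answer to question (3) is yes if
and only if $A$ is ordinary. Theorem \ref{descent} answers question (4). The
proofs do not use \eqref{pulita}. We do not treat singular varieties, nor do we
classify the convergent isocrystals that fail to be overconvergent.

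\subsection{Organization of the paper}
In Section \ref{s1} we show that a rank one convergent isocrystal has a lattice
stable under \emph{all} differential operators. This allows us to study it modulo
$p$ by Frobenius descent. In Section \ref{s2} we give a criterion of
overconvergence and construct the objects that appear in \eqref{intro}. Section
\ref{s3} contains the classification. It is proved first for projective
varieties, through the Picard scheme, and then in general by an alteration and a
trace argument. Section \ref{s4} treats discretely valued fields, recovers
\eqref{pulita}, and extends Pulita's normal form to several variables.

\section{Definitions and Notations}\label{s1}

\subsection{General notations}
Let $C$ be a complete algebraically closed valued extension of $\QQ_p$, with ring
of integers $\OO_C$, maximal ideal $\m$ and residue field $k$. We fix an
embedding of $W:=W(k)$ in $\OO_C$ lifting the identity of $k$. We set
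\[
R:=\OO_C/p,\qquad
\m^\flat:=\varprojlim_{x\mapsto x^p}\m R=\varprojlim_{x\mapsto x^p}\m,\qquad
\omega:=|p|^{1/(p-1)}.
\]
Thus $R$ is a local $k$-algebra, and its maximal ideal consists of nilpotent
elements. A \emph{variety} is a smooth, connected, separated $k$-scheme of finite
type. Characters are continuous, and a \emph{power} always has a positive
exponent.

A variety $U$ is \emph{small} if it is affine and has an \'etale map
$t=(t_1,\dots,t_d):U\to\Aff^d$. It then lifts to an \'etale $W[t]$-algebra $B$.
Let $B^\dagger\subset\widehat B$ be the weak and the $p$-adic completions of $B$
(cf.\ \cite{vdP}). We set
\[
\cB:=\widehat B\,\widehat\otimes_W\OO_C,\qquad \cA:=\cB[1/p],
\]
and we denote by $\cA^\dagger\subset\cA$ the ring of overconvergent functions. It
is dense in $\cA$ and has the same maximal ideals. The spectral norm $|\cdot|$ of
$\cA$ is multiplicative, with unit ball $\cB$, so that
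$\cA^\times=C^\times\cB^\times$. This norm does not change when $U$ is shrunk. One
may always choose $t$ finite (\cite{Ke1}, \cite[Prop.~5.2]{Ac}), and then
$\cA^\dagger$ is finite \'etale over $C\langle t\rangle^\dagger$.

\subsection{Rank one isocrystals and their lattices}
We refer to \cite{LS} for convergent and overconvergent isocrystals. Both are
functorial in $X$ and glue for the Zariski topology, and the two notions agree if
$X$ is proper. We write $\Pdag(X/C)$ for the group of classes of rank one
overconvergent isocrystals.

Let $U$ be small. An integrable connection on $\cA e$ is given by a closed form
$\eta$, with $\nabla e=\eta\otimes e$. Put
$\partial^{[n]}:=\frac1{n!}(\partial/\partial t)^n$ for $n\in\mathbb N^d$, and
define the \emph{Taylor coefficients} $g_n$ by $\partial^{[n]}e=g_ne$. The
connection is \emph{convergent}, or solvable, if $|g_n|\lambda^{|n|}\to0$ for all
$\lambda<1$. It is \emph{overconvergent} if $\eta$ has coefficients in
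$\cA^\dagger$ and, for each $\lambda<1$, the same limit holds on some strict
neighborhood. Every rank one isocrystal has this form locally on $X$. Indeed line
bundles on $\Spm\cA$ extend to $\mathrm{Spf}\,\cB$ \cite[6.2.4]{Lu}, and in the
overconvergent case a basis can be approximated by an overconvergent one.

\begin{definition}
A \emph{lattice} on $X$ is a compatible system $M=(M/p^m)_{m\ge1}$ of invertible
crystals on the infinitesimal sites of $X_R$ over $\OO_C/p^m$. On a small open
subset it is an invertible $\cB$-module with a stratification, that is, with an
action of all the $\partial^{[n]}$. Its \emph{reduction} is the stratified line
bundle $M/\m M$ on $X$.
\end{definition}

Lattices satisfy \'etale descent. They can be described by cocycles. Cover $X$ by
small opens $U_\alpha$ on which $M$ is free. The completion of the product of the
lifts of $U_\alpha$ and $U_\beta$ along the diagonal has ring
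$\cB_{\alpha\beta}[[z_1,\dots,z_d]]$, where $\cB_{\alpha\beta}$ is attached to
$U_\alpha\cap U_\beta$. Then $M$ is given by a cocycle of units
$u_{\alpha\beta}$ of these rings.

The crystalline analogue of the next lemma is \cite[Prop.~2.10]{ES}.

\begin{lemma}\label{lattice}
Every rank one convergent isocrystal on $X$ comes from a lattice. An isomorphism
between two such isocrystals is a constant multiple of an isomorphism of
lattices.
\end{lemma}
\begin{proof}
The isocrystal is given by a cocycle of units $u_{\alpha\beta}$ on the tubes
$\Spm\cA_{\alpha\beta}\times\{|z|<1\}$. A series without zeros on the open unit
polydisc, with constant term $1$, has coefficients of absolute value $\le1$.
Applying this at each point of $\Spm\cA_{\alpha\beta}$, we get
$u_{\alpha\beta}\in C^\times\cdot\cB_{\alpha\beta}[[z]]^\times$. The constants
$|u_{\alpha\beta}|$ form a cocycle. It is a coboundary, because $X$ is
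irreducible. After rescaling the bases, the $u_{\alpha\beta}$ therefore define a
lattice. An isomorphism is given by units of the rings $\cA_\alpha$, and these
all have the same norm.
\end{proof}

From now on we identify classes of rank one convergent isocrystals with classes
of lattices.

\begin{lemma}\label{restr}
\begin{enumerate}
\item The horizontal sections of the trivial lattice modulo $p^m$ (resp.\ modulo
$\m$) are the constants.
\item Let $U\subset X$ be open and non-empty, and let $M$ be a lattice on $X$.
Every horizontal generator of $M|_U$ extends uniquely to one of $M$.
\end{enumerate}
\end{lemma}
\begin{proof}
We may assume that $X$ and $U$ are small, with rings $\cB\subset\cB'$, and that
$M=\cB e$. Extend $1$ to a $k$-basis of $\OO(X)$, and then of $\OO(U)$. Lifting
gives nested orthonormal bases of $\OO_C\subset\cB\subset\cB'$.

(1) A function on $X$ killed by all $\partial^{[n]}$, $n\neq0$, is a $p^j$-th
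power for every $j$, hence constant. Let $f\in\cB$ be horizontal modulo $p^m$. If
$f\notin\OO_C+p^m\cB$, we can write $f=c_0+cf_1$ with $c_0,c\in\OO_C$,
$|c|>|p^m|$, $f_1\in\cB$ and $\bar f_1\notin k$. Then $\bar f_1$ is horizontal, a
contradiction.

(2) Write the generator as $u^{-1}e$. Then $\partial^{[n]}u=g_nu$, with
$g_n\in\cB$. If $u\notin\cB$, write $u=u_0+cu_1$ with $u_0\in\cB$, $c\neq0$,
$u_1\in\cB'$ and $\bar u_1\notin\OO(X)$. Then
$\partial^{[n]}u_1-g_nu_1\in\cB[1/p]\cap\cB'=\cB$. So $\bar u_1$ generates in
$\OO(U)/\OO(X)$ a non-zero coherent torsion module stable under all differential
operators. This is impossible, since a coherent stratified module is locally
free. Hence $u\in\cB$. The same argument for the dual gives $u^{-1}\in\cB$.
\end{proof}

\subsection{Notations on stratified line bundles}\label{strat}
Let $S$ be $k$ or $R$, and let $X^{(j)}$ be the $j$-th Frobenius twist of $X$. The
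relative Frobenius maps $F^j:X_S\to X_S^{(j)}$ are faithfully flat. Their
equivalence relations are cofinal among the infinitesimal neighborhoods of the
diagonal. Hence a stratified line bundle on $X_S$ is the same thing as a sequence
of line bundles $D_j$ on $X_S^{(j)}$, with isomorphisms $F^*D_{j+1}\cong D_j$
(Katz, cf.\ \cite[Th.~1.3]{Gi}). We call the $D_j$ its \emph{antecedents}. The
same description holds for stratified $\mathbb G_a$-torsors.

A \emph{tower} on a scheme is a sequence of line bundles $E=(E_j)_{j\ge0}$, with
isomorphisms $E_{j+1}^{\otimes p}\cong E_j$. The absolute Frobenius raises line
bundles to the $p$-th power, and $k$ is perfect. So the group $\Pstr(X)$ of
classes of stratified line bundles on $X$ is also the group of classes of towers
on $X$. Since $\OO(X)^\times/k^\times$ is free of finite rank, this gives an exact
sequence
\begin{equation}\label{pstr}
0\to(\OO(X)^\times/k^\times)\otimes(\ZZ_p/\ZZ)\to\Pstr(X)\to
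\varprojlim_p\Pic(X)\to0 .
\end{equation}

\subsection{Notations on formal groups}
Let $A$ be an abelian variety over $k$, of dimension $g$ and $p$-rank $r$. The
pro-$p$ part of $\pi_1(A)$ is $T_pA\cong\ZZ_p^r$. Let $\Phi$ be the formal group
of $A^\vee$, so that $\Phi(R)=\ker(A^\vee(R)\to A^\vee(k))$. We have
$\Phi=\Phi^\mu\times\Phi^\circ$, where
$\Phi^\mu=\Hom(T_pA,\widehat{\mathbb G}_m)$ and $\Phi^\circ$ is local-local of
dimension $g-r$. Pull back of line bundles by the relative Frobenius of $A$ is
the Verschiebung $V$ of $A^\vee$. We set
\[
\tPhi(A):=\varprojlim_p\Phi^\circ(R).
\]
This is the universal cover of $\Phi^\circ$ (cf.\ \cite[\S3.1]{SW}). It is a
$\QQ_p$-vector space, and an additive contravariant functor of $A$.

\begin{lemma}\label{FV}
The map $(y_j)_j\mapsto(F^jy_j)_j$ is an isomorphism
$\tPhi(A)\to\varprojlim_V\Phi^{\circ(j)}(R)$. Moreover
$\tPhi(A)\cong\Phi^\circ(\m^\flat)$.
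\end{lemma}
\begin{proof}
Since $V$ is nilpotent on $\Phi^\circ[p]$, some $V^h$ is divisible by $p$. Write
$V^{hj}=p^ju_j$. Then $pu_{j+1}=u_jV^h$, $F^ju_j=V^{hj-j}$ and
$u_jF^{hj}=p^{hj-j}$. So $(x_j)_j\mapsto(u_jx_{hj})_j$ is an inverse. Exchanging
$F$ and $V$ gives $\tPhi(A)\cong\varprojlim_F\Phi^{\circ(-j)}(R)$. This is
$\Phi^\circ(\m^\flat)$, because $F$ raises coordinates to the $p$-th power.
\end{proof}

\section{Construction of overconvergent isocrystals}\label{s2}

\subsection{A criterion of overconvergence}

\begin{lemma}\label{primitive}
Let $U$ be small and let $h\in\cA$. If $dh$ is overconvergent, then
$h\in\cA^\dagger$.
\end{lemma}
\begin{proof}
Assume first that $d=1$. We may take for $\cA^\dagger$ the algebra defined by a
smooth proper lift of the compactification of $U$. At each point at infinity, $h$
has an expansion $\sum_{n\in\ZZ}c_nz^n$. The function $h$ is overconvergent if and
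only if, at each of these points, $c_{-n}$ decreases exponentially. To see this,
subtract from $h$ a series of integral rational functions having the same polar
parts up to a bounded order, as provided by Riemann--Roch. The condition is the
same for $h$ and for $dh/dz$.

In general, choose $t$ finite. The trace form of $\cA^\dagger$ over
$C\langle t\rangle^\dagger$ is perfect. So it suffices to show that
$\mathrm{Tr}(bh)=\sum c_nt^n$ is overconvergent for all $b\in\cA^\dagger$. Let
$C_i$ be the completed algebraic closure of $C(t_j:j\ne i)$, for the Gauss norm.
Base change to $C_i\langle t_i\rangle^\dagger$ turns $U$ into a finite union of
small curves. By the first case there is $\rho>1$ such that $|c_n|\rho^{n_i}$ is
bounded, for each $i$. Then $|c_n|\rho^{|n|/d}$ is bounded.
\end{proof}

\begin{proposition}\label{crit}
\begin{enumerate}
\item A convergent isomorphism between rank one overconvergent isocrystals is
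overconvergent. Hence $\Pdag(X/C)$ is a subgroup of the group of classes of
lattices.
\item A lattice belongs to $\Pdag(X/C)$ if, locally on $X$, its form is
$\eta'+dh$, with $\eta'$ overconvergent and $h\in\cA$.
\item If a power of a lattice belongs to $\Pdag(X/C)$, then so does the lattice.
\end{enumerate}
\end{proposition}
\begin{proof}
By density, every $u\in\cA^\times$ can be written
\begin{equation}\label{unit}
u=v\exp(h),\qquad v\in(\cA^\dagger)^\times,\quad h\in\cA,\quad|h|<\omega .
\end{equation}

(1) Locally, the isomorphism is a unit $u$ such that $\dlog u$ is overconvergent.
By Lemma \ref{primitive}, the element $h$ in \eqref{unit} is overconvergent. The
bound $|h|<\omega$ persists on a strict neighborhood, so $u\in\cA^\dagger$.

(2) By (1), the question is local. Choose $h'\in\cA^\dagger$ with $|h'-h|<\omega$,
and multiply the basis by $\exp(h'-h)$. The form is now overconvergent. Choose $t$
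finite, and let $|\cdot|_\rho$ be the spectral norm above the polydisc of radius
$\rho$. For $\rho>1$ close to $1$, the recursion that defines the $g_n$ gives
$|g_n|_\rho\le c^{|n|}$ for some $c\ge1$. On the other hand $|g_n|_1\le1$. Now
$\log|b|_\rho$ is a convex function of $\log\rho$, because
$|b|_\rho=\max_i|b_i|_\rho^{1/i}$, where the $b_i$ are the coefficients of the
characteristic polynomial of $b$. Hence $|g_n|_{\rho^s}\le c^{s|n|}$ for
$0\le s\le1$. Letting $s$ tend to $0$ gives overconvergence.

(3) Locally $m\eta=\eta'+\dlog u$, with $\eta'$ overconvergent. Apply
\eqref{unit} and (2).
\end{proof}

\subsection{Lattices attached to characters}
A character $\chi:\pi_1(X)\to\OO_C^\times$ has finite image modulo $p^m$, for
every $m$. Twisting the trivial lattice by $\chi$ gives, by \'etale descent, a
lattice $L_\chi$.

\begin{lemma}\label{char}
The homomorphism $\chi\mapsto L_\chi$ is injective. Its image consists of the
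lattices $M$ such that every $M/p^m$ is \'etale locally trivial. The reduction of
$L_\chi$ is trivial if and only if $\chi$ has values in $1+\m$.
\end{lemma}
\begin{proof}
Suppose that $M/p^m$ is \'etale locally trivial. By Lemma \ref{restr}(1), its
horizontal sections form a locally constant sheaf of free $\OO_C/p^m$-modules of
rank one, from which $M/p^m$ is recovered by extension of scalars. Since $X$ is
normal, this sheaf is given by a character of $\pi_1(X)$. The construction is
compatible with change of $m$, and is inverse to $\chi\mapsto L_\chi$. The same
argument applies modulo $\m$.
\end{proof}

\begin{proposition}\label{torsion}
Every lattice of finite order is isomorphic to some $L_\chi$, with $\chi$ of
finite order.
\end{proposition}
\begin{proof}
Suppose that $M^{\otimes m}$ is trivial. By Lemma \ref{char}, it suffices to show
that $M$ is \'etale locally trivial. So let $X$ be small, let $M=\cB e$, and let
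$u\in\cB^\times$ be such that $ue^{\otimes m}$ is horizontal. The algebra
$D:=\cA[y]/(y^m-u)$ is finite \'etale over $\cA$, with group $\mu_m(C)$, and $ye$
is horizontal. Let $D^\circ$ be its ring of power bounded elements.

Let $\mathfrak n$ be a maximal ideal of $D^\circ$. It is a closed point of the
canonical reduction of $\Spm D$, and lies over a closed point $x$ of $X$. Since
$M$ is trivial on the residue polydisc of $x$, the function $u$ has an $m$-th root
there. The preimage of this polydisc in $\Spm D$ is therefore a disjoint union of
$m$ polydiscs, freely permuted by $\mu_m(C)$. By a theorem of Bosch
\cite[Satz~6.1]{Bo}, the formal fibers of a reduced equidimensional affinoid over
$C$ are connected. So the formal fiber of $\mathfrak n$, which is not empty, lies
in just one of these polydiscs. Hence no element $\zeta\ne1$ of $\mu_m(C)$ fixes
$\mathfrak n$.

If a finite group acts freely on the maximal ideals of a ring, then the ring is
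finite \'etale over its invariants \cite[Th.~1.3]{CHR}. Thus $D^\circ$ is finite
\'etale over $\cB$. It lifts a finite \'etale cover of $X$, on which $M$ is
trivial.
\end{proof}

\subsection{The lattice attached to a tower}
Let $E$ be a tower on $X_R$. Let $U\subset T$ be a nilpotent thickening, over
$\OO_C/p^m$, of an open subset of $X_R$. For $j$ large, the $p^j$-th power map of
$\OO_T^\times$ factors through a homomorphism $\OO_U^\times\to\OO_T^\times$.
Pushing out $E_j$ along it gives a line bundle on $T$, which does not depend on
$j$. This is the usual construction of Teichm\"uller representatives.

\begin{definition}
These line bundles form a lattice, denoted by $E^\sharp$. A tower on $X$ is viewed
as a tower on $X_R$ by base change. An element $y\in\tPhi(A)$ is viewed as a tower
of line bundles on $A_R$ rigidified at the origin, and so defines a lattice
$y^\sharp$ on $A$.
\end{definition}

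The construction commutes with tensor products and pull backs. If $s$ is a local
generator of $E_j$, then $s^{p^j}$ is killed, in $E^\sharp/p$, by the
$\partial^{[n]}$ with $n\ne0$ and all $n_i<p^j$. So the $j$-th antecedent of
$E^\sharp/p$ is the pull back of $E_j$ by the projection $X_R^{(j)}\to X_R$ lying
over the $p^j$-th power map of $R$. This has two consequences.
\begin{enumerate}
\item[(a)] For $E\in\Pstr(X)$, the reduction of $E^\sharp$ is $E$.
\item[(b)] For $y=(y_j)_j\in\tPhi(A)$, the antecedents of $y^\sharp/p$ are the
points $F^jy_j\in\Phi^{\circ(j)}(R)$. The reduction of $y^\sharp$ is trivial.
\end{enumerate}

The lattice $y^\sharp$ is overconvergent, because $A$ is proper. To treat
$E^\sharp$ we use Dwork's operator $\psi$, and his observation that it improves
convergence.

\begin{proposition}\label{teich}
For all $E\in\Pstr(X)$ we have $E^\sharp\in\Pdag(X/C)$.
\end{proposition}
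\begin{proof}
We may assume that $X$ is small, that the $t_i$ are invertible, and that $E_0$ is
trivial. Let $\varphi$ be the lift of the absolute Frobenius with
$\varphi(t_i)=t_i^p$. Each of the rings $B^\dagger$, $\widehat B$ is stable under
$\varphi$, and is free over its image with basis $t^I$, $0\le I_i<p$ (cf.\
\cite{vdP}). Set $\psi(\sum t^I\varphi(b_I)):=b_0$ and
$\theta_i:=t_i\partial/\partial t_i$. Then
\[
\psi(\varphi(b)b')=b\,\psi(b'),\qquad\psi\theta_i=p\,\theta_i\psi .
\]

\emph{Step 1: every $h\in\widehat B$ with $\psi(h)=h$ lies in $B^\dagger$.} Let
$x_1,\dots,x_s$ generate the $W$-algebra $B$. Given $c>0$ and $m\ge0$, let
$B_m\subset B^\dagger$ be the set of sums $\sum_{j\ge0}p^jf_j(x)$, where $f_j$ is
a polynomial over $W$ of degree $\le m+cj$. We have
$B_mB_{m'}\subset B_{m+m'}$ and $pB_{m+c}\subset B_m$. Moreover $B_m$ is closed in
$\widehat B$. Indeed it is a continuous image of a product of finitely generated
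$W$-modules, and such a product is linearly compact.

Fix $c$ so large that $B_c$ contains the finitely many elements
$(\varphi(x_i)-x_i^p)/p$ and $\psi(x^I)$, $0\le I_i<p$. Then
$x^{pJ+I}-x^I\varphi(x^J)\in pB_{|pJ+I|+c}$. It follows that
\[
\psi(B_m)\subset B_{m/p+c}+p\,\psi(B_{m+c}),
\]
and, by iteration, that $\psi(B_m)\subset B_{m/p+c}$. So every element of $B$ is
sent into $B_{3c}$ by all high powers of $\psi$. If $\psi(h)=h$, we get
$h\in B_{3c}+p^n\widehat B$ for all $n$. Hence $h\in B_{3c}$.

\emph{Step 2.} The construction of $E^\sharp$ can be carried out over $W$. Let
$\eta=\sum h_i\dlog t_i$, with $h_i\in\widehat B$, be its form in some basis. The
pull back of $E$ by the absolute Frobenius is $E^{\otimes p}$. This gives an
isomorphism $\varphi^*E^\sharp\cong(E^\sharp)^{\otimes p}$, which is the canonical
one modulo $p$. So $\varphi^*\eta=p\eta+\dlog u$, with $u\in1+p\widehat B$. Write
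$\log u=pb$, with $b\in\widehat B$. Then $\varphi(h_i)=h_i+\theta_ib$, and
therefore
\[
h_i=\psi(h_i)+p\,\theta_i\psi(b).
\]
Put $b':=\sum_{j\ge1}(p\psi)^j(b)$. The last equality says that
$h_i-\theta_ib'$ is fixed by $\psi$. By Step 1, $\eta-db'$ is overconvergent. We
conclude by Proposition \ref{crit}(2).
\end{proof}

\section{Classification of rank one overconvergent isocrystals}\label{s3}

\subsection{Survey of the results}
Let $X$ be a variety with a base point. Let $a:X\to A$ be its Albanese morphism,
that is, the universal pointed morphism to an abelian variety. A rational map
from $X$ to an abelian variety is defined everywhere. So $A$ does not change when
$X$ is shrunk.

\begin{definition}
We denote by $\Ch(X)$ the group of characters $\pi_1(X)\to1+\m$ having a power
that is the pull back of a character $\pi_1(A)\to1+\m$.
\end{definition}

\begin{theorem}[Main Theorem]\label{main}
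The map $(E,\chi,y)\mapsto E^\sharp\otimes L_\chi\otimes a^*y^\sharp$ is an
isomorphism
\[
\Pstr(X)\oplus\Ch(X)\oplus\tPhi(A)\;\xrightarrow{\ \sim\ }\;\Pdag(X/C).
\]
The first term is described by \eqref{pstr}, the third is
$\Phi^\circ(\m^\flat)$, and the second lies in an exact sequence
\begin{equation}\label{ch}
0\to\Het(X,\mu_{p^\infty}(C))\to\Ch(X)\xrightarrow{\ \log\ }
\Hom_{\ZZ_p}(T_pA,C)\to0 .
\end{equation}
\end{theorem}

Now let $K$ be any complete valued extension of $\QQ_p$. Its valuation need not be
discrete, and its residue field $k_0$ need not be perfect. Take for $C$ the
completion of $K^{\mathrm{alg}}$, and set $G_K:=\mathrm{Gal}(K^{\mathrm{alg}}/K)$.

\begin{theorem}\label{descent}
Let $X_0$ be a $k_0$-scheme such that $X:=X_0\otimes k$ is a variety. There is an
exact sequence
\[
0\to\Pdag(X_0/K)\to\Pdag(X/C)^{G_K}\to\mathrm{Br}(K).
\]
The last map is zero if $X_0$ has a rational point.
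\end{theorem}

\subsection{Proofs of the statements}
For any abelian variety $A'$ we set
\[
\Gamma(A'):=\Hom(T_pA',1+\m)\oplus\tPhi(A'),\qquad
N_\gamma:=L_\chi\otimes y^\sharp\quad\text{for }\gamma=(\chi,y)\in\Gamma(A').
\]
The group $\Gamma(A')$ is divisible. The lattice $N_\gamma$ is overconvergent and
has trivial reduction. Since $\Gamma$ is an additive functor, the pull back of
$\gamma$ by the addition of $A'$ is the sum of its pull backs by the two
projections. Hence, for morphisms $c,c'$ from a variety to $A'$,
\begin{equation}\label{add}
(c+c')^*N_\gamma\cong c^*N_\gamma\otimes c'^*N_\gamma .
\end{equation}
In particular $N_\gamma$ is invariant under translations.

\subsubsection{\textbf{Projective varieties}}

\begin{proposition}\label{proj}
Let $Y$ be a projective variety, with Albanese morphism $b:Y\to A'$.
\begin{enumerate}
\item If $b^*N_{(\chi,y)}$ is trivial, then $y=0$.
\item Every lattice $M$ on $Y$ with trivial reduction has a power of the form
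$b^*N_\gamma$, with $\gamma\in\Gamma(A')$.
\end{enumerate}
\end{proposition}
\begin{proof}
\emph{Step 1: computation modulo $p$.} Let $P$ be the Picard scheme of $Y$. The
map $b^*$ identifies $A'^\vee$ with $P^0_{\mathrm{red}}$, and $P^0/A'^\vee$ is
killed by some $p^e$. Let $\Phi$ be the formal group of $A'^\vee$. We have
$\mathrm H^0(Y_R^{(j)},\OO)=R$ for all $j$. So, by \ref{strat}, the group of
classes of stratified line bundles on $Y_R$ is $\varprojlim_{F^*}P^{(j)}(R)$. It
contains
\begin{equation}\label{two}
\varprojlim_V\Phi^{(j)}(R)=\varprojlim_V\Phi^{\mu(j)}(R)\;\oplus\;
\varprojlim_V\Phi^{\circ(j)}(R).
\end{equation}
Since $V$ is an isomorphism on $\Phi^\mu$, the first summand is
$\Phi^\mu(R)=\Hom(T_pA',1+\m R)$. Under the duality of abelian varieties, a
character corresponds to the line bundle that it defines by descent
\cite[\S15]{Mu}. So $\chi\mapsto b^*L_\chi/p$ maps $\Hom(T_pA',1+\m)$ onto the
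first summand. By (b) and Lemma \ref{FV}, $y\mapsto b^*y^\sharp/p$ maps
$\tPhi(A')$ isomorphically onto the second. This proves (1).

If $M$ has trivial reduction, the antecedents of $M/p$ lie in the kernels of
$P^{(j)}(R)\to P^{(j)}(k)$. Their $p^e$-th powers then define an element of
\eqref{two}. Replacing $M$ by $M^{\otimes p^e}\otimes b^*N_\gamma$ for a suitable
$\gamma$, we may assume that $M/p$ is trivial.

\emph{Step 2: each $M/p^m$ is trivial on a finite \'etale cover.} We argue by
induction on $m$, following Ogus's computation of infinitesimal cohomology
\cite{Og}. Suppose that $M/p^m$ is trivial on a connected finite \'etale cover
$Y'$. On $Y'$, the lattice $M$ is given by a cocycle $1+p^mc_{\alpha\beta}$.
Modulo $p$, the $c_{\alpha\beta}$ define a stratified $\mathbb G_a$-torsor on
$Y'_R$. Its antecedents have classes
\[
c_j\in\mathrm H^1(Y'^{(j)},\OO)\otimes_kR,\qquad F^*c_{j+1}=c_j .
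\]
Each $c_j$ lies in the image of every iterate of $F^*$. By Artin--Schreier theory
it therefore lies in the $R$-span of the finite group $\Het(Y',\mathbb F_p)$. So
all the $c_j$ vanish on one connected finite \'etale cover $Y''$ of $Y'$. The
antecedents can be trivialized there in a compatible way, because
$\mathrm H^0(Y_R''^{(j)},\OO)=R$ for all $j$. Hence $M/p^{m+1}$ is trivial on
$Y''$.

\emph{Step 3.} By Lemma \ref{char}, $M\cong L_\chi$ for some
$\chi:\pi_1(Y)\to1+\m$. The map $\pi_1(Y)^{\mathrm{ab}}\to\pi_1(A')$ is surjective
with finite kernel \cite[Lemma~5]{KL}. So a power of $\chi$ comes from $A'$.
\end{proof}

\subsubsection{\textbf{Extension across the boundary}}
The next lemma is the degree one case of the comparison between logarithmic and
overconvergent cohomology (cf.\ \cite{BC}). We include a proof valid over $C$.

\begin{lemma}\label{laurent}
Let $\overline U$ be small, and suppose that the divisors $t_i=0$, for
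$1\le i\le s$, are irreducible. Let $Z:=\Spm\cA$ and
$Z_\lambda:=\{|t_1|,\dots,|t_s|\ge\lambda\}\subset Z$, where $\lambda<1$. Let
$\eta$ be a closed form on $Z_\lambda$. After increasing $\lambda$, we have
\[
\eta=\eta_0+\sum_{i\le s}a_i\dlog t_i+dh,
\]
where $\eta_0$ is a closed form on $Z$, $a_i\in C$, and $h\in\OO(Z_\lambda)$.
\end{lemma}
\begin{proof}
Put $Z':=\{|t_2|,\dots,|t_s|\ge\lambda\}$ and $H:=Z'\cap\{t_1=0\}$. Since $t$ is
\'etale, the part $|t_1|<1$ of $Z'$ is the product of $H$ with the open unit disc.
For $\lambda<|t_1|<1$ write
\[
\eta=\sum_{n\in\ZZ}t_1^n(\alpha_n\dlog t_1+\beta_n),
\]
with functions $\alpha_n$ and forms $\beta_n$ on $H$. As $\eta$ is closed,
$d\alpha_n=n\beta_n$. Hence $\eta=\alpha_0\dlog t_1+\beta_0+dh$, where
$h=\sum_{n\ne0}\alpha_nt_1^n/n$.

The function $\alpha_0$ is locally constant, and the locus $|t_2\cdots t_s|=1$ in
$H$ is connected. After increasing $\lambda$, the function $\alpha_0$ is thus a
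constant $a_1$. Choose $\mu\in|C^\times|$ with $\lambda<\mu<1$. By Tate
acyclicity, $h=h^+-h^-$ on $|t_1|=\mu$, where $h^+$ and $h^-$ are analytic on the
parts $|t_1|\ge\mu$ and $|t_1|\le\mu$ of $Z'$. The forms
$\eta-a_1\dlog t_1-dh^+$ and $\beta_0-dh^-$ glue to a closed form on $Z'$. We
conclude by induction on $s$.
\end{proof}

\begin{proposition}\label{extend}
Let $Y$ be the complement of a strict normal crossings divisor in a variety $\Yb$.
Let $M\in\Pdag(Y/C)$ have trivial reduction. Then a power of $M$ extends to a
lattice on $\Yb$ with trivial reduction.
\end{proposition}
\begin{proof}
Fix a horizontal generator $\bar e$ of the reduction. Cover $\Yb$ by finitely many
opens $\overline U$ as in Lemma \ref{laurent}, such that $U:=\overline U\cap Y$ is
given by $t_1\cdots t_s\neq0$. Lift $\bar e|_U$ to a basis $e$ of the lattice. By
approximation, we may assume that $e$ is a basis of $M$ on some $Z_\lambda$. Write
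its form as in Lemma \ref{laurent}.

Choose $m\geq1$ such that $|mh|<\omega$ on the tube of $U$, for each member of the
cover. Then $\exp(-mh)e^{\otimes m}$ is a basis of $M^{\otimes m}$ that lifts
$\bar e^{\otimes m}$. Its form is $m\eta_0+\sum ma_i\dlog t_i$. Since $\bar e$ is
horizontal, its Taylor coefficients satisfy $|g_n|<1$ for $n\ne0$.

We claim that $\alpha:=ma_1$ is zero. For $l\ge1$, the function
$t_1^lg_{(l,0,\dots,0)}$ is analytic on $Z$, has norm $<1$, and equals
$\binom\alpha l$ on $t_1=0$. So $|\binom\alpha l|<1$ for all $l\ge1$. If
$\alpha\ne0$, let $j\ge0$ be minimal with $|\alpha|\ge|p^j|$. Then $|\alpha|<|i|$
for $0<i<p^j$, and
\[
\Bigl|\binom{\alpha}{p^j}\Bigr|=\Bigl|\frac{\alpha}{p^j}\Bigr|
\prod_{0<i<p^j}\Bigl|\frac{\alpha-i}{i}\Bigr|\ge1 .
\]
This contradiction proves the claim. In the same way all the $a_i$ vanish.

The $g_n$ are therefore analytic on $Z$, of norm $<1$ for $n\ne0$. They define an
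extension of the lattice $M^{\otimes m}$ to $\overline U$. By Lemma
\ref{restr}(2), these extensions glue. The section $\bar e^{\otimes m}$
trivializes the reduction.
\end{proof}

\subsubsection{\textbf{Proof of Theorem \ref{main}}}
The map takes its values in $\Pdag(X/C)$, by Propositions \ref{teich} and
\ref{crit}(3). By (a), $E\mapsto E^\sharp$ is a section of the reduction map. It
remains to show that $(\chi,y)\mapsto L_\chi\otimes a^*y^\sharp$ is a bijection
onto the kernel of the reduction map. By Proposition \ref{crit}(1), we may work
with lattices.

By de Jong \cite[Th.~4.1]{dJ}, there is a generically \'etale alteration
$f:Y\to X$, where $Y$ is the complement of a strict normal crossings divisor in a
projective variety $\Yb$. Let $b:\Yb\to A'$ be the Albanese morphism. Up to a
translation, $a\circ f=q\circ b$ for a homomorphism $q:A'\to A$. It is surjective,
because $a(X)$ generates $A$.

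\emph{Surjectivity.} Let $M\in\Pdag(X/C)$ have trivial reduction. By Propositions
\ref{extend} and \ref{proj}(2), there are $m\ge1$ and $\gamma\in\Gamma(A')$ such
that $f^*M^{\otimes m}\cong b^*N_\gamma$ on $Y$.

Let $U\subset X$ be a dense open subset over which $f$ is finite \'etale, of degree
$n$. Let $U'\to U$ be a Galois closure, and let
$\sigma_1,\dots,\sigma_n:U'\to f^{-1}(U)$ be the morphisms over $U$. The sum
$\sum_ib\circ\sigma_i$ is Galois invariant, so it descends to a morphism
$U\to A'$. Up to a translation, this morphism is $c\circ a$, for a homomorphism
$c:A\to A'$. By \eqref{add}, we have on $U'$
\[
a^*N_{c^*\gamma}\;\cong\;\bigotimes_i\sigma_i^*b^*N_\gamma\;\cong\;M^{\otimes mn}.
\]

Choose $\delta\in\Gamma(A)$ with $mn\delta=c^*\gamma$, and put
$M':=M\otimes a^*N_{-\delta}$. Then $M'^{\otimes mn}$ has a horizontal generator on
$U'$. The Galois group multiplies this generator by constants, so a power of it
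descends to $U$. By Lemma \ref{restr}(2), $M'$ has finite order on $X$. By
Proposition \ref{torsion}, $M'\cong L_{\chi'}$, with $\chi'$ of finite order. The
reduction of $M'$ is trivial, so $\chi'$ has values in $1+\m$ and belongs to
$\Ch(X)$. Thus $M\cong L_{\chi'}\otimes a^*N_\delta$ has the required form.

\emph{Injectivity.} Suppose that $L_\chi\otimes a^*y^\sharp$ is trivial. Write
$\chi^m=a^*\chi'$, and put $\gamma:=(\chi',my)\in\Gamma(A)$. Then
$b^*N_{q^*\gamma}$ is trivial on $Y$, hence on $\Yb$ by Lemma \ref{restr}(2).
Proposition \ref{proj}(1) gives $q^*(my)=0$. Now $q$ has a section up to isogeny,
and $\tPhi(A)$ has no torsion. So $y=0$. Then $\chi=1$, by Lemma \ref{char}.

\emph{The sequence \eqref{ch}.} The maps $\pi_1(Y)\to\pi_1(\Yb)\to\pi_1(A')$ and
$q$ are surjective. So the image of $\pi_1(X)$ in $T_pA$ is open. Hence, if
$\chi^m=a^*\chi'$, the homomorphism $\log\chi:=\frac1m\log\chi'$ depends only on
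$\chi$. It vanishes exactly when $\chi$ has finite order. The map $\log$ is
surjective, since $\log(1+\m)=C$. \qed

\subsubsection{\textbf{Proof of Theorem \ref{descent}}}
Let $L/K$ be finite. Let $\cA_L^\dagger$ be the dagger algebra of a lift, over
$\OO_L$, of a small open subset, and let $\cA^\dagger$ be its base change to $C$.
We use two facts. First, $(\cA^\dagger)^{G_L}=\cA_L^\dagger$. This follows from
$C^{G_L}=L$ \cite{Ax}, since $\cA_L^\dagger$ is finite projective over
$L\langle t\rangle^\dagger$ for a suitable $t$. Secondly, $\HdR(\cA_L^\dagger)$ is
finite dimensional, and $\HdR(\cA^\dagger)=\HdR(\cA_L^\dagger)\otimes_LC$. Vezzani
\cite{Ve} proves this with no assumption on the valuation.

\emph{Step 1: isomorphisms.} Let $M_1$, $M_2$ be rank one objects over $L$ that
become isomorphic over $C$. The morphisms between them over $C$ form a line, with
a semilinear action of $G_L$. Evaluation at a point defined over a finite
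extension shows that this line has a generator fixed by an open subgroup. By
Hilbert 90, it has a generator fixed by $G_L$. By the first fact, this generator
is defined over $L$. Thus $\Hom_C(M_1,M_2)=\Hom_L(M_1,M_2)\otimes_LC$. In
particular the first map of the theorem is injective.

\emph{Step 2: an invariant class $M$ is defined over a finite extension.} Locally,
$M$ is given by an overconvergent form $\eta$, and
$\sigma\eta-\eta\in\dlog(\cA^\dagger)^\times$ for $\sigma\in G_L$. If $|u-1|<1$,
then $\dlog u$ is exact. So the image of $\dlog(\cA^\dagger)^\times$ in
$\HdR(\cA^\dagger)$ is a quotient of the finitely generated group
$\OO(U)^\times/k^\times$. The stabilizer of the class of $\eta$ is thus closed and
of countable index. By Baire's theorem it is open. After enlarging $L$, the second
fact gives $\eta=\eta_0+dh$, with $\eta_0$ defined over $L$. Choose $h'$, defined
over a finite extension, with $|h'-h|<\omega$. Multiplying the basis by
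$\exp(h'-h)$ shows that $M$ is locally defined over a finite extension.

Take a finite cover of $X$ by such opens, and a point $x$ lying in all of them. We
may assume that these data are defined over one field $L$. Rescale the local
models so that they induce the same $L$-structure on the fiber at $x$. By Step 1,
the transition isomorphisms are then defined over $L$. So $M$ has a model $M_L$.

\emph{Step 3.} We may assume that $L/K$ is Galois. By Step 1, there are
isomorphisms $\sigma^*M_L\cong M_L$ for $\sigma\in\mathrm{Gal}(L/K)$. The
automorphism group of $M_L$ is $L^\times$. So the failure of the cocycle condition
is a class in $\mathrm H^2(\mathrm{Gal}(L/K),L^\times)\subset\mathrm{Br}(K)$. By
Galois descent for modules, it vanishes if and only if $M$ is defined over $K$. If
$X_0$ has a rational point, we normalize the isomorphisms so that they preserve a
basis of the fiber at this point. They then satisfy the cocycle condition. \qed

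\section{Applications}\label{s4}

\subsection{Smaller fields of coefficients}

\begin{corollary}
Let $K$ be a complete subfield of $C$ containing $W$, with $K^{\mathrm{alg}}$
dense in $C$. Put $\m_K^\flat:=\varprojlim_{x\mapsto x^p}(\m\cap K)$. For every
variety $X$,
\[
\Pdag(X/K)\cong\Pstr(X)\oplus\{\chi\in\Ch(X)\text{ with values in }K\}
\oplus\Phi^\circ(\m_K^\flat).
\]
If $K$ is discretely valued, the last term is zero.
\end{corollary}
\begin{proof}
Since $G_K$ fixes $W$, the isomorphism of Theorem \ref{main} is equivariant. Take
invariants and apply Theorem \ref{descent}. If the valuation is discrete, no
non-zero element of $\m\cap K$ has $p^j$-th roots in $K$ for all $j$.
\end{proof}

\begin{example}
Let $X$ be a supersingular elliptic curve, with formal group $\widehat X$. Then
$\Ch(X)=0$, and $\Pdag(X/C)\cong X(k)\oplus\widehat X(\m^\flat)$. The non-zero
elements of the second summand have trivial reduction and do not come from
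characters. So the direct analogue of \eqref{pulita} fails for $X$.
\end{example}

\subsection{The Robba ring}\label{robba}
Let $K$ be arbitrary, with residue field $k_0$. By the elementary results of
\cite[\S1.2]{Pu}, a solvable rank one module over $\cR_K$ is a tensor product of
two solvable modules. The first has solution $T^{a_0}$, with $a_0\in\ZZ_p$. The
second is defined by a polynomial form in $t=T^{-1}$. If the product is trivial,
then $a_0\in\ZZ$, and by the transfer theorem the second factor has a solution on
a disc $|t|<1+\varepsilon$. Hence
\[
\Psol(\cR_K)=\ZZ_p/\ZZ\oplus\Pdag(\Aff^1_{k_0}/K).
\]
For the affine line, $\Pstr=0$ and $A=0$. Theorems \ref{main} and \ref{descent}
give
\[
\Psol(\cR_K)\cong\ZZ_p/\ZZ\oplus\Het(\Aff^1_k,\mu_{p^\infty}(C))^{G_K}.
\]
Taking the union over the fields $K(\mu_{p^m})$ and applying
Artin--Schreier--Witt theory, we obtain \eqref{pulita}.

\subsection{$\boldsymbol\pi$-exponentials in several variables}
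Let $(\xi_j)_{j\ge0}$ be a compatible system of primitive $p^{j+1}$-th roots of
unity, and put $\pi_j:=\xi_j-1$.

\begin{corollary}
Let $X\subset\Aff^d_k$ be the complement of distinct irreducible hypersurfaces,
with reduced equations $\bar h_1,\dots,\bar h_s$. Let $h_l\in W[t]$ lift
$\bar h_l$. Then
\[
\Pdag(X/C)\cong(\ZZ_p/\ZZ)^s\oplus\CW(\OO(X))/(F-1)\CW(\OO(X)).
\]
Every rank one overconvergent isocrystal on $X$ has a basis in which its form is
\[
\sum_{l=1}^sa_l\dlog h_l+
\sum_{j=0}^m\pi_{m-j}\sum_{i=0}^jf_i^{\,p^{j-i}-1}df_i,
\]
with $a_l\in\ZZ_p$ and $f_0,\dots,f_m\in W[t,1/(h_1\cdots h_s)]$.
\end{corollary}
\begin{proof}
Here $A=0$ and $\Pic(X)=0$. The first assertion follows from Theorem \ref{main},
from \eqref{pstr}, and from Artin--Schreier--Witt theory.

The forms $\sum a_l\dlog h_l$ define overconvergent lattices, whose reductions
exhaust $\Pstr(X)$. It remains to treat the character attached to a Witt vector
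$(\bar f_0,\dots,\bar f_m)=\sum_iV^i[\bar f_i]$. This character is the product of
the pull backs, by the maps $\bar f_i:X\to\Aff^1$, of the characters attached to
the vectors $(t,0,\dots,0)$ with $m-i+1$ entries. By \cite[\S4.6]{Pu} and
\ref{robba}, the latter correspond to the forms $\dlog E_{m-i}(t)$, where
$E_n(t)=\exp(\sum_{j=0}^n\pi_{n-j}t^{p^j}/p^j)$. The double sum in the statement
is $\sum_i\dlog E_{m-i}(f_i)$.
\end{proof}

\end{document}
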